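\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{{\mathbb{R}^n}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

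\title[Optimal sets for eigenvalue sums]{Optimal sets for sums of Dirichlet eigenvalues converge to the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the sets that minimize $\lambda_1+\dots+\lambda_k$ among all open subsets of $\Rn$ of unit volume converge to a ball as $k\to\infty$. This holds in every dimension, with no convexity or regularity imposed on the competitors. The convergence is uniform: the minimizers are trapped between two concentric balls whose radii have the same limit, and their perimeters stay bounded. The same is true for the maximizers of Riesz means of any order $\gamma\geq1$. We also obtain two-term expansions for the optimal values. The proof builds on the scheme that Enciso, Hidalgo-Palencia and Ros-Oton used to confine volume-constrained minimizers in the whole space. The main difficulty is to make it independent of the number of eigenfunctions.
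\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The search for the shapes of given volume whose Dirichlet eigenvalues $\lambda_1(\Om)\leq\lambda_2(\Om)\leq\cdots$ are as small as possible started with the fundamental tone, for which Faber and Krahn showed that the answer is the ball. A basic problem involving higher eigenvalues is
\begin{equation}\label{eq:sum}
\min\big\{\lambda_1(\Om)+\dots+\lambda_k(\Om):\ \Om\subset\Rn,\ |\Om|=1\big\},
\end{equation}
which asks for the container that gives the least energy to $k$ free fermions. Minimizers exist by the work of Bucur~\cite{Buc} and Mazzoleni and Pratelli~\cite{MP}, and they can be taken open~\cite{BMPV}. Their boundaries are smooth outside a small singular set~\cite{KL,MTV}, and the eigenfunctions satisfy there the overdetermined conditions $u_j=0$ and $\sum_{j\leq k}|\nabla u_j|^2=\text{constant}$. For a recent study of these sums near the ball, see~\cite{Baur}.

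There is little hope of finding the minimizers explicitly, but Weyl's law predicts their behavior for large~$k$. Set $L_{\gamma,n}:=(2\pi)^{-n}\int_\Rn(1-|\xi|^2)_+^\gamma\,d\xi$. For a fixed smooth bounded set of unit volume, one has~\cite{FG}
\begin{equation}\label{eq:weyl}
\sum_{j\leq k}\lambda_j(\Om)=\frac{nk}{n+2}\Big(\frac k{L_{0,n}}\Big)^{\frac2n}+\frac{L_{1,n-1}}4\Per(\Om)\Big(\frac k{L_{0,n}}\Big)^{1+\frac1n}+o(k^{1+\frac1n}).
\end{equation}
The first term does not see the shape, and the second one is least for the ball. This raises the question of whether the minimizers converge to a ball. The same question arises, as $\Lambda\to\infty$, for the Riesz means
\begin{equation}\label{eq:riesz}
\max\Big\{\sum_j(\Lambda-\lambda_j(\Om))_+^\gamma:\ \Om\subset\Rn,\ |\Om|=1\Big\}.
\end{equation}
The expansion~\eqref{eq:weyl} does not answer it, since it is not uniform in~$\Om$. A minimizer could a priori split into many pieces, grow long tentacles, or develop holes and oscillations at the scale of the wavelength~$k^{-1/n}$.

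Asymptotic problems of this kind have been much studied since Antunes and Freitas~\cite{AF} showed that the rectangles minimizing $\lambda_k$ converge to a square. Under a perimeter constraint in the plane, where minimizers are automatically convex, convergence to the disk was proved by Bucur and Freitas~\cite{BF} for $\lambda_k$ and by Freitas~\cite{Fre} for sums; see also~\cite{vdB}. Under a volume constraint, the leading term of the minimum in~\eqref{eq:sum} is given by the Berezin--Li--Yau inequality~\cite{Ber,LY,Fre}. The closest results on the limit shape are those of Larson~\cite{Lar} and of Frank and Larson~\cite{FL1,FL2}. They prove that the maximizers of~\eqref{eq:riesz} \emph{among convex sets} converge to a ball, for all $\gamma\geq1$ and in a range below~$1$. Convexity provides both the compactness of the class and a uniform version of~\eqref{eq:weyl}. Without it, the available bounds for the diameter and the perimeter of minimizers~\cite{Buc,MP,BM} depend on~$k$.

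Our goal is to answer the question for the original problems~\eqref{eq:sum} and~\eqref{eq:riesz}, where all sets compete.

\subsection{Main results}

Let $B^*$ be the ball of unit volume centered at the origin. We pose both problems among quasi-open sets, where optimizers exist by~\cite{MP}. By outer regularity and scaling, the optimal values are the same among open sets, so our results apply in particular to every open optimizer. Inclusions in the statements are understood up to sets of measure zero.

\begin{theorem}\label{th:sum}
Let $n\geq2$, and let $\Om_k$ be any minimizer of~\eqref{eq:sum}. There are points $x_k\in\Rn$ and numbers $\ep_k\to0$ such that
\[
(1-\ep_k)B^*\subset\Om_k-x_k\subset(1+\ep_k)B^*,
\]
and $\Per(\Om_k)\leq C(n)$ for all large~$k$. Furthermore, there is a constant $\sigma_1=\sigma_1(n)>0$ such that
\[
\sum_{j\leq k}\lambda_j(\Om_k)=\frac{nk}{n+2}\Big(\frac k{L_{0,n}}\Big)^{\frac2n}+\sigma_1\Per(B^*)\Big(\frac k{L_{0,n}}\Big)^{1+\frac1n}+o(k^{1+\frac1n}).
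\]
\end{theorem}

As far as we know, even the boundedness of the diameters is new, already in the plane. The same proof covers Riesz means.

\begin{theorem}\label{th:riesz}
Let $n\geq2$ and $\gamma\geq1$, and let $\Om_\Lambda$ be any maximizer of~\eqref{eq:riesz}. As $\Lambda\to\infty$, the following hold:
\begin{enumerate}
\item There are $x_\Lambda\in\Rn$ and $\ep_\Lambda\to0$ such that $(1-\ep_\Lambda)B^*\subset\Om_\Lambda-x_\Lambda\subset(1+\ep_\Lambda)B^*$. Moreover, $\Per(\Om_\Lambda)\leq C(n,\gamma)$.
\item There is a constant $0<\sigma_\gamma\leq\frac14L_{\gamma,n-1}$ such that
\[
\sum_j(\Lambda-\lambda_j(\Om_\Lambda))_+^\gamma=L_{\gamma,n}\Lambda^{\gamma+\frac n2}-\sigma_\gamma\Per(B^*)\Lambda^{\gamma+\frac{n-1}2}+o(\Lambda^{\gamma+\frac{n-1}2}).
\]
For $\gamma=1$, this is the constant of Theorem~\ref{th:sum}.
\item If $\gamma\geq\frac32$, then $\sigma_\gamma=\frac14L_{\gamma,n-1}$, which is the coefficient in Weyl's law.
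\end{enumerate}
\end{theorem}

For $1\leq\gamma<\frac32$ we do not know whether $\sigma_\gamma$ is the Weyl coefficient, and the proof of convergence does not need its value. We make no claim about $\gamma<1$ or about the individual eigenvalue $\lambda_k$, for which the identification of the leading term is already equivalent to P\'olya's conjecture~\cite{CE}.

\subsection{Ideas of the proof and relation to earlier work}

We follow the scheme with which Enciso, Hidalgo-Palencia and Ros-Oton~\cite{EHR}, building on Alt and Caffarelli~\cite{AC}, solve overdetermined problems by minimizing under a volume constraint in all of~$\Rn$. They show that a constrained minimizer is almost an unconstrained one, and deduce continuity and non-degeneracy estimates. Each point of the minimizer then carries a definite amount of volume, so there are boundedly many clusters of components, each of bounded diameter. Translating these clusters into a fixed region restores compactness.

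Two new difficulties appear here. The first is that the Alt--Caffarelli estimates only reach the scale of one wavelength, whereas we need non-degeneracy up to the scale of the whole set. At larger scales the spectral term and the volume term cancel to leading order. We therefore work with their difference, the deficit in the Berezin--Li--Yau inequality, and show that it behaves like a perimeter when a ball is removed or filled. The volume constraint is handled by sliding the content of a well-chosen cube, in the spirit of Almgren's volume-fixing variations~\cite{Alm}.

The second difficulty is to identify the limit without a two-term Weyl law. We locate a piece of the boundary whose energy per unit area is at most the average, and cover the facets of a large polytope with rigid copies of it. If the limit were not a ball, a nearly round polytope would give a better competitor. This argument comes from the theory of $\Gamma$-convergence~\cite{MM,DM}.

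Some spectral tools are also borrowed. Remainder terms in the Berezin--Li--Yau inequality have a long history, see e.g.~\cite{Mel,Wei,KVW,GLW}. The representation of the deficit as a sum of two nonnegative terms is used in~\cite{FLP}, and a related one in~\cite{FLLS}. Localized traces appear in~\cite{FG}, and the trial state of Lemma~\ref{lem:loc}(3) in~\cite{FG,HPS}. Lemma~\ref{lem:kernel} is a standard consequence of finite propagation speed, cf.~\cite{Saf}.

The plan is as follows. Section~\ref{sec:aux} contains estimates for the deficit of an arbitrary set. In Section~\ref{sec:basic} we put both problems in a common form, and in Section~\ref{sec:almost} we remove the volume constraint. Non-degeneracy is proved in Section~\ref{sec:nondeg}, and the bounds for the diameter and the perimeter in Section~\ref{sec:diam}. Section~\ref{sec:boundary} contains the covering construction, and Section~\ref{sec:proof} the proof of the theorems. One standard argument is left to Appendix~\ref{app}.

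\section{Notation and auxiliary results}\label{sec:aux}

The positive constants $c,C$ depend only on $n$ and $\gamma$. The letters $\Om,\Om',\Om_j,G$ denote quasi-open sets of finite measure, and $H^1_0(\Om)$ consists of the functions in $H^1(\Rn)$ that vanish quasi-everywhere outside~$\Om$. We write $H_\Om$ for the Dirichlet Laplacian, $u_j$ for its orthonormal eigenfunctions, and $\Pi_E$ for the projection onto those with $\lambda_j<E$. Functions of $H_\Om$ are extended by zero to $L^2(\Rn)$. The norm of $L^2$ is $\|\cdot\|$, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. Since the heat kernel of $H_\Om$ is bounded by that of $H_\Rn=-\Delta$,
\begin{equation}\label{eq:rho}
\rho_E:=\sum_{\lambda_j<E}u_j^2\leq C\,\one_\Om\qquad\text{for }E\leq2.
\end{equation}
We will often use the functions
\[
\Theta(t):=\min\{t,t^{1-\frac1n}\},\qquad\vartheta(t):=\min\{1,(2t-\tfrac12)_+\}.
\]
The first is increasing and subadditive. The second vanishes for $t\leq\frac14$ and equals $1$ for $t\geq\frac34$. We also fix a real even Schwartz function $\varkappa$ on~$\Rn$ such that convolution with $\varkappa$ is a Fourier multiplier with values in $[0,1]$, equal to~$1$ on~$B_3$.

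\subsection{The deficit and its localization}

For $E>0$, let $W(E):=L_{1,n}E^{1+n/2}$, so that $W'(E)=L_{0,n}E^{n/2}$. We define
\[
T_E(\Om):=\sum_j(E-\lambda_j(\Om))_+,\qquad D_E(\Om):=W(E)|\Om|-T_E(\Om),
\]
and call $D_E$ the \emph{deficit}. Let $q_E(v):=\|\nabla v\|^2-E\|v\|^2$. For a Lipschitz function $0\leq\chi\leq1$, set
\[
D_E(\Om;\chi):=W(E)\int_\Om\chi^2+\inf\sum_jq_E(v_j).
\]
The infimum runs over the countable families $v_j\in H^1_0(\Om)$ with $\sum_j\|v_j\|_{H^1}^2<\infty$ and
\begin{equation}\label{eq:pauli}
\sum_j|\langle v_j,f\rangle|^2\leq\|\chi f\|^2\qquad\text{for all }f\in L^2(\Rn).
\end{equation}
By the variational principle for sums of eigenvalues, $D_E(\Om;1)=D_E(\Om)$.

If $\chi$ is bounded, and either Lipschitz or in $H^1(\Rn)$, testing the equation of $u_j$ with $\chi^2u_j$ gives
\begin{equation}\label{eq:ims}
\sum_{\lambda_j<E}q_E(\chi u_j)=-\sum_{\lambda_j<E}(E-\lambda_j)\|\chi u_j\|^2+\int|\nabla\chi|^2\rho_E.
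\end{equation}
In particular, if moreover $0\leq\chi\leq1$ and all the products $\chi u_j$ belong to $H^1_0(\Om')$, then
\begin{equation}\label{eq:cut}
T_E(\Om)-T_E(\Om')\leq\int\big(2(1-\chi^2)+|\nabla\chi|^2\big)\rho_2\qquad\text{for }E\leq2.
\end{equation}

\begin{lemma}[Localization]\label{lem:loc}
The following hold:
\begin{enumerate}
\item $D_E(\Om;\chi)$ is nonnegative and upper semicontinuous in~$E$. It depends on $\Om$ only through $\Om\cap\supp\chi$.
\item If $\chi_1^2+\dots+\chi_N^2=1$ and $E\leq2$, then
\[
D_E(\Om)\leq\sum_iD_E(\Om;\chi_i)\leq D_E(\Om)+C\sum_i\int_\Om|\nabla\chi_i|^2.
\]
\item If $w\in H^1_0(\Om)$ and $0\leq w\leq\chi$, then
\[
D_E(\Om;\chi)\leq W(E)\int_\Om(\chi^2-w^2)+W'(E)\|\nabla w\|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $e_\xi(x):=e^{i\xi\cdot x}$. Taking $f=\one_\Om e_\xi$ in~\eqref{eq:pauli} gives $\sum_j|\langle v_j,e_\xi\rangle|^2\leq\int_\Om\chi^2$. Hence
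\[
\sum_jq_E(v_j)=(2\pi)^{-n}\int(|\xi|^2-E)\sum_j|\langle v_j,e_\xi\rangle|^2\,d\xi\geq-W(E)\int_\Om\chi^2.
\]
An infimum of continuous functions of $E$ is upper semicontinuous. Finally, \eqref{eq:pauli} forces each $v_j$ to vanish almost everywhere, hence quasi-everywhere, in the open set $\Rn\setminus\supp\chi$.

(2) The union of admissible families for the $\chi_i$ is admissible for $\chi=1$, which gives the first inequality. For the second, use the families $\{\chi_iu_j\}_{\lambda_j<E}$ together with~\eqref{eq:ims} and~\eqref{eq:rho}.

(3) Take $v_j:=w\phi_j$, where $\{\phi_j\}$ is a real orthonormal basis of the functions with Fourier support in $\{|\xi|^2\leq E\}$. The sums $\sum_j\phi_j^2=W'(E)$ and $\sum_j(|\nabla\phi_j|^2-E\phi_j^2)=-W(E)$ are constant, so $\sum_jq_E(v_j)=-W(E)\|w\|^2+W'(E)\|\nabla w\|^2$.
\end{proof}

Suppose now that $\Om\subset\Om'$, where $\Om'=\Rn$ is allowed, and let $\Pi_E$ refer to~$\Om$. We split $H_{\Om'}-E$ into its positive and negative parts in the formula $-T_E(\Om)=\sum_{\lambda_j<E}q_E(u_j)$. This yields
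\begin{equation}\label{eq:R}
\begin{split}
\cR_E(\Om,\Om')&:=\int_\Om(E-H_{\Om'})_+(x,x)\,dx-T_E(\Om)\\
&\phantom{:}=\big\|(H_{\Om'}-E)_+^{1/2}\Pi_E\big\|_\HS^2+\big\|(\one_\Om-\Pi_E)(E-H_{\Om'})_+^{1/2}\big\|_\HS^2.
\end{split}
\end{equation}
Note that $\cR_E(\Om,\Rn)=D_E(\Om)$. To use this identity for other $\Om'$ we need the next lemma, which is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:kernel}
Assume that $B_r(x)\subset\Om$ with $r>0$. Then
\[
(E-H_\Om)_+(x,x)\geq W(E)-C(1+r)^{-2}\qquad\text{for }0<E\leq2.
\]
Moreover, for each $p\in C^\infty_c(\R)$,
\[
\|p(H_\Om)(x,\cdot)\|\leq C_p,\qquad\|p(H_\Om)(x,\cdot)-p(H_\Rn)(x,\cdot)\|\leq C_p(1+r)^{-2}.
\]
\end{lemma}

\subsection{Comparison with a diffuse perimeter}

Define
\[
\cP(\Om):=\min_{w\in H^1_0(\Om)}\int_\Om\big(|\nabla w|^2+(1-w)^2\big).
\]
The minimizer $w_\Om=(1+H_\Om)^{-1}\one_\Om$ satisfies $0<w_\Om\leq1$ a.e.\ in~$\Om$. Testing its equation with $w_\Om$ shows that $\cP(\Om)=\int_\Om(1-w_\Om)$.

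By the coarea formula, $\int_{1/4}^{3/4}\Per(\{w_\Om>t\})\,dt\leq4\int(1-w_\Om)|\nabla w_\Om|\leq2\cP(\Om)$. Thus some superlevel set $\widehat\Om\subset\Om$ satisfies $\Per(\widehat\Om)+|\Om\setminus\widehat\Om|\leq C\cP(\Om)$. Applying to $\widehat\Om$ the isoperimetric inequality and the translation estimate in $BV$, we obtain
\begin{equation}\label{eq:iso}
\Theta(|\Om|)\leq C\cP(\Om),\qquad|\Om\triangle(\Om+y)|\leq C(1+|y|)\cP(\Om)\quad\text{for }y\in\Rn.
\end{equation}

\begin{proposition}\label{prop:compare}
We have $D_E(\Om)\leq C(1+E)^{1+n/2}\cP(\Om)$ for all $E>0$, and $D_E(\Om)\geq c\,\cP(\Om)$ for $\frac12\leq E\leq2$.
\end{proposition}

\begin{proof}
The upper bound is Lemma~\ref{lem:loc}(3) with $\chi=1$ and $w=w_\Om$.

For the lower bound, we compute both norms in~\eqref{eq:R} with plane waves and keep only the frequencies $|\xi|<\frac12$:
\[
(2\pi)^nD_E(\Om)\geq\int_{|\xi|<1/2}\Big(\big\|(H_\Rn-E)_+^{1/2}\Pi_Ee_\xi\big\|^2+\tfrac14\|\one_\Om e_\xi-\Pi_Ee_\xi\|^2\Big)\,d\xi.
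\]
Choose $\xi$ for which the integrand is at most its average, and let $z:=e_{-\xi}\,\Pi_Ee_\xi\in H^1_0(\Om)$. Since $|\xi+\eta|^2-E\geq c|\eta|^2$ for $|\eta|\geq3$,
\[
\|z-\one_\Om\|^2+\|\nabla(z-\varkappa*z)\|^2\leq CD_E(\Om).
\]
Hence $\nabla z=\nabla\varkappa*\one_\Om+Y$, where the first term is bounded by $C$ and $\|Y\|^2\leq CD_E(\Om)$. The function $w:=\vartheta(\operatorname{Re}z)$ belongs to $H^1_0(\Om)$, and its gradient vanishes a.e.\ where $|z-\one_\Om|<\frac14$. Therefore
\[
|w-\one_\Om|+|\nabla w|\leq C\big(|z-\one_\Om|+|Y|\big),
\]
and it suffices to use $w$ in the definition of $\cP(\Om)$.
\end{proof}

\subsection{Cutting, filling and gluing}

We will need to compare deficits at many values of $E$ at once.

\begin{definition}
Let $a,b\geq0$. We say that $\Om'$ is a \emph{competitor for $\Om$ with cost $a$ and gain $b$} if
\[
D_E(\Om')\leq D_E(\Om)+a-b\,\one_{\{E\geq1/2\}}\qquad\text{for all }0<E\leq2.
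\]
\end{definition}

It is important that the costs in the next lemma only involve the part of $\Om$, or of its complement, that is being modified.

\begin{lemma}[Cutting and filling]\label{lem:cutfill}
Let $r>0$.
\begin{enumerate}
\item $\Om\setminus\overline{B_r}$ is a competitor with cost $C|\Om\cap\{r-1<|x|<r+1\}|$ and gain $c\,\Theta(|\Om\cap B_r|)$.
\item $\Om\cup B_r$ is a competitor with cost $C\int_{B_r\setminus\Om}(1+r-|x|)^{-2}\,dx$ and gain $c\,\Theta(|B_r\setminus\Om|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use~\eqref{eq:cut} and~\eqref{eq:rho} with $\Om'=\Om\setminus\partial B_r$ and $\chi=\min\{1,\dist(\cdot,\partial B_r)\}$. This gives
\[
D_E(\Om\setminus\overline{B_r})+D_E(\Om\cap B_r)\leq D_E(\Om)+C|\Om\cap\{r-1<|x|<r+1\}|.
\]
The term $D_E(\Om\cap B_r)$ is nonnegative. For $E\geq\frac12$ it is at least $c\,\Theta(|\Om\cap B_r|)$, by Proposition~\ref{prop:compare} and~\eqref{eq:iso}.

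(2) Set $\Om':=\Om\cup B_r$, $A:=B_r\setminus\Om$ and $J:=\int_A(1+r-|x|)^{-2}\,dx$. By~\eqref{eq:R},
\begin{equation}\label{eq:fill}
T_E(\Om')-T_E(\Om)=\cR_E(\Om,\Om')+\int_A(E-H_{\Om'})_+(x,x)\,dx.
\end{equation}
Lemma~\ref{lem:kernel} then yields $D_E(\Om')\leq D_E(\Om)+CJ-\cR_E(\Om,\Om')$. Since $\cR_E\geq0$, it remains to prove that
\begin{equation}\label{eq:gain}
\cR_E(\Om,\Om')\geq c\,\Theta(|A|)-CJ\qquad\text{for }\tfrac12\leq E\leq2.
\end{equation}

Fix $f,p\in C^\infty_c(\R;[0,1])$ with $f(0)=1$, $\supp f\subset(-\frac14,\frac14)$, $p=1$ on $[0,3]$ and $p=0$ on $[4,\infty)$. Let $g:=(1-p)^{1/2}$. On $[0,\infty)$ we have $fg=0$, $f^2\leq4(E-\cdot)_+$ and $g^2\leq(\cdot-E)_+$. Writing $H:=H_{\Om'}$, it follows that
\[
-g(H)\one_Af(H)=g(H)\one_\Om f(H)=g(H)\Pi_Ef(H)+g(H)(\one_\Om-\Pi_E)f(H).
\]
So, by~\eqref{eq:R},
\[
C\cR_E(\Om,\Om')\geq\|g(H)\one_Af(H)\|_\HS^2=\int_A\|f(H)(x,\cdot)\|^2\,dx-\int_A\int_Ap(H)(x,y)\,f^2(H)(x,y)\,dy\,dx.
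\]
By Lemma~\ref{lem:kernel} and the Cauchy--Schwarz inequality in~$y$, replacing $H$ by $H_\Rn$ changes the right hand side by at most~$CJ$. With the Fourier transform one finds
\[
\|g(H_\Rn)\one_Af(H_\Rn)\|_\HS^2=c\iint f(|\xi|^2)^2g(|\xi+\eta|^2)^2|\widehat{\one_A}(\eta)|^2\,d\xi\,d\eta\geq c\int_{|\eta|\geq3}|\widehat{\one_A}|^2\geq c\tau,
\]
where $\tau:=\|\one_A-\varkappa*\one_A\|^2$.

Finally, let $\phi:=\vartheta(\varkappa*\one_A)$. Its gradient is bounded by $C$ and vanishes a.e.\ outside a set of measure at most $16\tau$. By the Sobolev inequality, $|\{\phi=1\}|^{1-1/n}\leq C\tau$. Also $|A\setminus\{\phi=1\}|\leq16\tau$. Hence $\Theta(|A|)\leq C\tau$, and~\eqref{eq:gain} follows.
\end{proof}

The last operation joins two sets along the boundary of the cube $Q_\ell:=(-\ell,\ell)^n$. Given $h\geq2$ and $\ell\geq10h$, let $S_t:=\{x:||x|_\infty-\ell|<t\}$ and
\[
\alpha_\pm:=\frac\pi2\min\Big\{1,\Big(3\pm\frac{\ell-|x|_\infty}h\Big)_+\Big\},\qquad\chi_\pm:=\cos\alpha_\pm,\qquad\chi_0:=\sin\alpha_-\sin\alpha_+.
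\]
Then $\chi_-$ is supported in $\overline{Q_{\ell-2h}}$, $\chi_+$ vanishes in $Q_{\ell+2h}$, $\chi_0$ is supported in $\overline{S_{3h}}$, and $\chi_-^2+\chi_0^2+\chi_+^2=1$.

More generally, take finitely many rigidly moved functions of the form $\chi_\pm$ with disjoint supports. The product of the corresponding sines completes them to a partition as in Lemma~\ref{lem:loc}(2). Each of them contributes at most $C\ell^{n-1}/h$ to the error term there.

\begin{lemma}[Gluing]\label{lem:glue}
For $i=1,2$, let $w_i\in H^1_0(\Om_i)$ with $0\leq w_i\leq1$, and set $d\mu_i:=(|\nabla w_i|^2+\one_{\Om_i}-w_i)\,dx$. Then $G:=(\Om_1\cap Q_{\ell+1})\cup(\Om_2\setminus\overline{Q_\ell})$ satisfies, for $E\leq2$,
\[
D_E(G;\chi_0)\leq C\Big(\mu_1(S_{3h})+\mu_2(S_{3h})+|(\Om_1\triangle\Om_2)\cap S_1|+\frac{\ell^{n-1}}h\Big).
\]
\end{lemma}

\begin{proof}
Let $\zeta:=\min\{1,(\ell+1-|x|_\infty)_+\}$ and $w:=\zeta w_1+(1-\zeta)w_2\in H^1_0(G)$. Since $|w_1-w_2|^2\leq\one_{\Om_1\triangle\Om_2}+\sum_i(\one_{\Om_i}-w_i)$, we have
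\[
\one_G-w^2+|\nabla w|^2\leq C\sum_i\big(|\nabla w_i|^2+\one_{\Om_i}-w_i\big)+C\one_{(\Om_1\triangle\Om_2)\cap S_1}.
\]
Now apply Lemma~\ref{lem:loc}(3) to the function $\chi_0w$.
\end{proof}

When $w_i=w_{\Om_i}$, the total mass of $\mu_i$ is at most $2\cP(\Om_i)$.

\section{Basic properties of the rescaled problems}\label{sec:basic}

We dilate the sets so that the relevant eigenvalues are of order one. For problem~\eqref{eq:riesz} we dilate to volume $V=\Lambda^{n/2}$. The problem then becomes the minimization of
\begin{equation}\tag{R}\label{F:R}
\cF(\Om):=L_{\gamma,n}|\Om|-\sum_j(1-\lambda_j(\Om))_+^\gamma=\int D_E(\Om)\,d\nu(E).
\end{equation}
Here $\nu:=\delta_1$ if $\gamma=1$, and $d\nu:=\gamma(\gamma-1)(1-E)^{\gamma-2}\one_{(0,1)}\,dE$ if $\gamma>1$.

For problem~\eqref{eq:sum} we dilate to volume $V=k/L_{0,n}$, and set $\nu:=\delta_1$ and
\begin{equation}\tag{S}\label{F:S}
\cF(\Om):=\max_{E>0}\big(D_E(\Om)-\beta(E)|\Om|\big),\qquad\beta(E):=W(E)-W(1)-W'(1)(E-1).
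\end{equation}
Since $\max_E(kE-T_E(\Om))=\sum_{j\leq k}\lambda_j(\Om)$, we have $\cF(\Om)=\sum_{j\leq k}\lambda_j(\Om)-\frac{nk}{n+2}$ when $|\Om|=k/L_{0,n}$. For other volumes the same formula holds, with the sum interpolated linearly in~$k$.

In both cases we write
\[
\overline D:=\int D_E\,d\nu(E),\qquad\cM(V):=\min\{\cF(\Om):|\Om|=V\}.
\]
At fixed volume, $\cF$ is a continuous nondecreasing function of finitely many eigenvalues. In case~\eqref{F:R} this uses that at most $CV$ of them are below~$1$, by~\eqref{eq:rho}. Every such function attains its minimum among quasi-open sets of given volume~\cite{MP}.

In case~\eqref{F:S}, let $E_\Om$ be a point where the maximum is attained. Since $\cF\geq D_1\geq0$, we have $\beta(E_\Om)|\Om|\leq D_{E_\Om}(\Om)$. Moreover $\beta(E)\geq c(E-1)^2(1+E)^{n/2-1}$. By Proposition~\ref{prop:compare}, there is $c_0>0$ such that
\begin{equation}\label{eq:fermi}
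\cP(\Om)\leq c_0|\Om|\quad\Longrightarrow\quad\tfrac12\leq E_\Om\leq2\quad\text{and}\quad\beta(E_\Om)\leq C\frac{\cP(\Om)}{|\Om|}.
\end{equation}
In both cases, then, $\cF\geq\overline D\geq c\cP$, and $\cF(\Om)\leq C\cP(\Om)$ whenever $\cP(\Om)\leq c_0|\Om|$. Comparing with a ball and using~\eqref{eq:iso}, we see that any minimizer of large volume $V=R^n$ satisfies
\begin{equation}\label{eq:apriori}
cR^{n-1}\leq\cP(\Om)\leq C\overline D(\Om)\leq C\cM(V)\leq CR^{n-1}.
\end{equation}

\begin{assumption}
Until the end of Section~\ref{sec:diam}, we assume that
\begin{equation}\tag{H}\label{H}
\text{$\Om$ minimizes $\cF$ among sets of volume $V=R^n$, and $R$ is large.}
\end{equation}
\end{assumption}

\begin{lemma}\label{lem:transfer}
Assume~\eqref{H}. Let $\Om'$ be a competitor with cost $a\leq c_1V$ and gain~$b$, where $c_1>0$ is a small constant. If $\delta:=||\Om'|-V|\leq V/2$, then
\[
\cM(|\Om'|)\leq\cF(\Om')\leq\cM(V)+Ca-cb+C\delta/R.
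\]
\end{lemma}

\begin{proof}
In case~\eqref{F:R}, integrate with respect to $\nu$ and note that $\nu([\frac12,1])>0$.

In case~\eqref{F:S}, we have $\cP(\Om')\leq CD_1(\Om')\leq C(R^{n-1}+a)\leq c_0|\Om'|$. So~\eqref{eq:fermi} applies to $E:=E_{\Om'}$, and
\[
\cF(\Om')\leq D_E(\Om)-\beta(E)V+a-b+\beta(E)\delta\leq\cF(\Om)+a-b+C(R^{n-1}+a)\frac\delta V.\qedhere
\]
\end{proof}

\section{Almost minimality without the volume constraint}\label{sec:almost}

Creating or removing a separate piece of volume $\delta$ changes the energy by an amount of order $\Theta(\delta)$. In this section we show that the volume of a large minimizer can be changed by $\delta$ at a much lower price.

\begin{proposition}[Continuity of the minimal energy]\label{prop:volume}
Let $V=R^n$ be large and $\delta:=|V'-V|\leq V/4$. Then
\[
|\cM(V')-\cM(V)|\leq C\min\Big\{R^{-1/2}\delta,\ \delta^{\frac{2n-3}{2n-1}}+\frac\delta R\Big\}.
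\]
\end{proposition}

\begin{proof}
By symmetry, it suffices to bound $\cM(V')-\cM(V)$ from above when $\delta\leq V/2$. Let $\Om$ be as in~\eqref{H}.

\subsubsection*{Step 1: Dilations}
Set $D_E:=0$ for $E\leq0$. Since $T_E$ is convex in $E$, the function $D_E(\Om)-CVE^2$ is concave on $[-1,4]$. On this interval, $0\leq D_E(\Om)\leq CR^{n-1}$. Taking difference quotients with step $R^{-1/2}$, we find that $E\mapsto D_E(\Om)$ is Lipschitz on $[0,3]$ with constant $CR^{n-1/2}$.

Let $t^n=V'/V$. As $D_E(t\Om)=t^{-2}D_{t^2E}(\Om)$, the set $t\Om$ is a competitor with cost $CR^{-1/2}\delta$. Lemma~\ref{lem:transfer} gives the first bound. It also gives the second one for bounded~$\delta$.

\subsubsection*{Step 2: Choice of a cube}
Fix a sign $\pm$ and a length $\ell$ with $C\leq\ell\leq cR$, and put $h:=\ell^{1/2}$. Consider
\[
\phi(x):=\frac{|\Om\cap(x+Q_\ell)|}{|Q_\ell|},\qquad\psi:=\vartheta(\phi).
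\]
Then $|\nabla\phi|\leq C/\ell$, and $\psi$ has compact support. By~\eqref{eq:iso} and~\eqref{eq:apriori}, $\|\phi-\one_\Om\|_{L^1}\leq C\ell R^{n-1}$. Consequently $|\{\psi=1\}|\geq V/2$, and $Z:=\{0<\psi<1\}$ has measure at most $C\ell R^{n-1}$. By the Loomis--Whitney inequality, there is a coordinate vector $e$ such that the lines parallel to $e$ that meet $\{\psi=1\}$ form a set of $(n-1)$-dimensional measure at least $cR^{n-1}$.

Let $y:=he$ and $d(x):=\pm(\psi(x-y)-\psi(x))$. We have $|d|\leq Ch/\ell<\frac12$, so $d$ vanishes outside $Z\cup(Z+y)$. Each of the above lines contains a segment of length $h$ on which $\psi\geq\frac12$. Summing along the progressions $x+\mathbb Zy$ shows that the integral of $d_+$ over such a line is at least~$h/2$. Thus $\int d_+\geq chR^{n-1}$. In view of the bounds for $|d|$ and $|Z|$, if $c'$ is a small constant, then
\[
X:=\{d\geq c'h/\ell\}\qquad\text{satisfies}\qquad|X|\geq c\ell R^{n-1}.
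\]

Let $\mu$ be the measure associated with $w_\Om$ as in Lemma~\ref{lem:glue}, and set
\[
a(x):=\mu(x+S_{4h})+\big|(\Om\triangle(\Om+y))\cap(x+S_1)\big|.
\]
By Fubini's theorem and~\eqref{eq:iso}, $\int a\leq Ch\ell^{n-1}R^{n-1}$. So $a\leq Ch\ell^{n-2}$ at some point of $X$, which we take as the origin.

\subsubsection*{Step 3: Sliding the content of the cube}
Let $G$ be given by Lemma~\ref{lem:glue} with $\Om_1=\Om+y$ and $\Om_2=\Om$. The functions $\chi_-(\cdot+y)$ and $\chi_+$ have disjoint supports. By Lemmas~\ref{lem:loc} and~\ref{lem:glue}, for $E\leq2$,
\begin{align*}
D_E(G)&\leq D_E(\Om;\chi_-(\cdot+y))+D_E(\Om;\chi_+)+D_E(G;\chi_0)\\
&\leq D_E(\Om)+Ca(0)+C\ell^{n-1}/h\leq D_E(\Om)+C\ell^{n-3/2}.
\end{align*}
On the other hand, $|G|-V$ differs from $|Q_\ell|(\phi(-y)-\phi(0))$ by at most~$a(0)$. Recall that $0\in X$ and that $\vartheta$ is nondecreasing and Lipschitz. Using also Lemma~\ref{lem:transfer}, we conclude that
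\begin{equation}\label{eq:step}
c_2\ell^{n-1/2}\leq\pm(|G|-V)\leq C_2\ell^{n-1/2},\qquad\cM(|G|)\leq\cM(V)+C\ell^{n-3/2}.
\end{equation}

\subsubsection*{Step 4: Iteration}
We move from $V$ towards $V'$ by applying~\eqref{eq:step} repeatedly, each time to a minimizer of the current volume. If the remaining distance is~$s$, we choose $\ell$ so that $C_2\ell^{n-1/2}=\min\{s,cR^{n-1/2}\}$. Then we never go past~$V'$.

While $s>cR^{n-1/2}$, each step increases $\cM$ by at most $C/R$ times its length. These steps contribute at most $C\delta/R$. Afterwards, each step reduces $s$ by a fixed factor and increases $\cM$ by at most $Cs^{(2n-3)/(2n-1)}$, and these contributions are dominated by a geometric series. We stop when $s$ falls below a large constant, and finish with Step~1.
\end{proof}

\begin{corollary}[Almost minimality]\label{cor:almost}
For each $\ep>0$ there is $\ep'>0$ with the following property. Assume~\eqref{H} with $R\geq1/\ep'$, and let $\Om'$ be a competitor with cost $a$ and gain~$b$. If $\delta:=||\Om'|-V|\leq\ep'V$, then
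\[
b\leq Ca+\ep\,\Theta(\delta),
\]
where $C$ does not depend on~$\ep$.
\end{corollary}

\begin{proof}
If $a\geq c_1V$, then $b\leq D_1(\Om)+a\leq Ca$. Otherwise, Lemma~\ref{lem:transfer} and Proposition~\ref{prop:volume} give
\[
b\leq Ca+C\min\big\{R^{-1/2}\delta,\ \delta^{\frac{2n-3}{2n-1}}+\delta/R\big\}.
\]
Note that $\frac{2n-3}{2n-1}<1-\frac1n$ and $\delta/R\leq(\ep')^{1/n}\delta^{1-1/n}$. So the second expression in the minimum gives the claim when $\delta$ exceeds some $\delta_0(\ep)$. For $\delta\leq\delta_0(\ep)$ and $R$ large, the first one does.
\end{proof}

From now on $\ep$ is a fixed constant, small enough that $\ep\,\Theta(\delta)$ can be absorbed by the gains that appear below.

\section{H\"older continuity and non-degeneracy}\label{sec:nondeg}

We first work at the scale of one wavelength, which is now the unit scale. Let $B$ be a ball with $|B|\leq\ep'V$. The function $E\mapsto T_E(\Om\cup B)-T_E(\Om)$ is nonnegative and nondecreasing, because its derivative is a difference of counting functions. Hence $\Om\cup B$ is a competitor with cost $W(2)|B\setminus\Om|$, whose gain is the value of this function at $E=\frac12$. By Corollary~\ref{cor:almost},
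\begin{equation}\label{eq:outward}
T_{1/2}(\Om\cup B)-T_{1/2}(\Om)\leq C|B\setminus\Om|.
\end{equation}

\begin{lemma}[H\"older continuity]\label{lem:holder}
Assume~\eqref{H}. Every real function $v$ in the range of $\Pi_{1/2}$ satisfies $\|v\|_{C^{0,1/2}(\Rn)}\leq C\|v\|$.
\end{lemma}

\begin{proof}
Let $\|v\|=1$. By~\eqref{eq:rho} and the Cauchy--Schwarz inequality, $|v|+|H_\Om v|\leq C$. Take a ball $B$ of radius $r\leq1$ and a real $\varphi\in H^1_0(B)$. Then $\varphi^\perp:=\varphi-\Pi_{1/2}\varphi$ belongs to $H^1_0(\Om\cup B)$, and $\|\varphi^\perp\|_{H^1}\leq C\|\nabla\varphi\|$.

Complete $v$ to an orthonormal basis of the range of $\Pi_{1/2}$, and replace $v$ by the normalization of $v+t\varphi^\perp$. The new family is still orthonormal, so~\eqref{eq:outward} gives
\[
q_{1/2}(v)-Cr^n\leq\frac{q_{1/2}(v+t\varphi^\perp)}{1+t^2\|\varphi^\perp\|^2}\qquad\text{for all }t\in\R.
\]
Expanding, we get $-2t\int\nabla v\cdot\nabla\varphi^\perp\leq Cr^n+Ct^2\|\nabla\varphi\|^2$. Moreover $\int\nabla v\cdot\nabla\varphi^\perp=\int\nabla v\cdot\nabla\varphi-\int\varphi\,H_\Om v$. Optimizing in $t$ yields
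\[
\Big|\int\nabla v\cdot\nabla\varphi\Big|\leq Cr^{n/2}\|\nabla\varphi\|.
\]
We take as $\varphi$ the difference between $v$ and its harmonic replacement in $B$, and obtain
\[
\int_{B_s(x)}|\nabla v|^2\leq C\Big(\frac sr\Big)^n\int_{B_r(x)}|\nabla v|^2+Cr^n\qquad\text{for }0<s\leq r\leq1.
\]
Since $\|\nabla v\|\leq1$, the usual iteration gives $\int_{B_r(x)}|\nabla v|^2\leq Cr^{n-1}$. Morrey's lemma concludes the proof (see~\cite[Chapter~III]{Gia}).
\end{proof}

For a measurable set $A$, we write $x\in\supp A$ if $|A\cap B_r(x)|>0$ for all $r>0$.

\begin{lemma}[Non-degeneracy at unit scale]\label{lem:unit}
Assume~\eqref{H}, and let $A$ be either $\Om$ or $\Rn\setminus\Om$. There is a constant $r_0$ such that $|A\cap B_{r_0}(x)|\geq c$ for all $x\in\supp A$.
\end{lemma}

\begin{proof}
We may assume that $x=0$. Let $m(r):=|A\cap B_r|$.

\subsubsection*{Case 1: $A=\Om$}
Let $1\leq r<r+2t\leq2$. Take a cutoff $\zeta$ supported in $B_{r+2t}$, equal to $1$ on $B_{r+t}$, with $|\nabla\zeta|\leq2/t$. The Faber--Krahn inequality, \eqref{eq:ims} and~\eqref{eq:rho} give
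\[
\int_{B_{r+t}}\rho_2\leq Cm(r+2t)^{2/n}\sum_{\lambda_j<2}\|\nabla(\zeta u_j)\|^2\leq Ct^{-2}m(r+2t)^{1+2/n}.
\]
Next, use~\eqref{eq:cut} with a function $\chi$ that vanishes on $B_r$ and equals $1$ outside $B_{r+t}$. It shows that $\Om\setminus\overline{B_r}$ is a competitor with cost $Ct^{-4}m(r+2t)^{1+2/n}$ and gain $W(\frac12)m(r)$. By Corollary~\ref{cor:almost},
\[
m(r)\leq Ct^{-4}m(r+2t)^{1+2/n}.
\]
De Giorgi's iteration along the radii $1+2^{-i}$ shows that $m(1)=0$ if $m(2)$ is below a small constant. Since $0\in\supp\Om$, we must have $m(2)\geq c$.

\subsubsection*{Case 2: $A=\Rn\setminus\Om$}
Let $\Om':=\Om\cup B_{r_0}$, and let $f$ be as in the proof of Lemma~\ref{lem:cutfill}. Set $\psi:=f(H_{\Om'})(0,\cdot)$ and $\psi_0:=f(H_\Rn)(0,\cdot)$. The latter is a fixed Schwartz function with $\psi_0(0)>0$. By Lemma~\ref{lem:kernel}, $\|\psi\|\leq C$ and $\|\psi-\psi_0\|\leq Cr_0^{-2}$.

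The function $\psi$ is a combination of eigenfunctions of $\Om'$ with eigenvalues below~$\frac14$. So $\psi=(\frac12-H_{\Om'})_+^{1/2}\widetilde\psi$ with $\|\widetilde\psi\|\leq C$. By~\eqref{eq:R}, \eqref{eq:fill} and~\eqref{eq:outward}, the function $v:=\Pi_{1/2}\psi\in H^1_0(\Om)$ satisfies
\[
\|\psi-v\|^2\leq C\big\|(\one_{\Om'}-\Pi_{1/2})(\tfrac12-H_{\Om'})_+^{1/2}\big\|_\HS^2=C\big(T_{1/2}(\Om')-T_{1/2}(\Om)\big)\leq Cm(r_0).
\]
On the other hand, $v$ is continuous and vanishes a.e.\ on $A$, so $v(0)=0$. Lemma~\ref{lem:holder} then implies that $\|v-\psi_0\|\geq c$. Altogether, $c\leq Cr_0^{-2}+Cm(r_0)^{1/2}$, with constants independent of~$r_0$. It suffices to take $r_0$ large.
\end{proof}

We can now carry this information up to the scale of the whole set.

\begin{proposition}[Non-degeneracy at large scales]\label{prop:density}
Assume~\eqref{H}, and let $A$ be either $\Om$ or $\Rn\setminus\Om$. Then
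\[
|A\cap B_r(x)|\geq cr^n\qquad\text{for all }x\in\supp A\text{ and }C\leq r\leq cR.
\]
\end{proposition}

\begin{proof}
Let $x=0$ and $m(r):=|A\cap B_r|$, with $m(r):=0$ for $r\leq0$. For $r\leq cR$, Lemma~\ref{lem:cutfill} and Corollary~\ref{cor:almost} give
\[
\Theta(m(r))\leq C\big(m(r+1)-m(r-1)\big)\qquad\text{or}\qquad\Theta(m(r))\leq C\int_0^r\frac{dm(t)}{(1+r-t)^2},
\]
according to whether $A$ is $\Om$ or its complement. In either case, integration in $r$ yields
\[
I(r):=\int_0^r\Theta(m(t))\,dt\leq Cm(r+1).
\]
By Lemma~\ref{lem:unit}, $I(r)\geq c$ for $r\geq r_0+1$. For these radii,
\[
I(r+2)\geq I(r)+\Theta(m(r+1))\geq I(r)+cI(r)^{1-1/n},
\]
and so $I(r+2)^{1/n}\geq I(r)^{1/n}+c$. It follows that $Cm(r+1)\geq I(r)\geq cr^n$.
\end{proof}

\section{Uniform bounds for the diameter and the perimeter}\label{sec:diam}

Let $U$ be the open $R$-neighborhood of $\supp\Om$. We call \emph{clusters} the intersections of $\Om$ with the connected components of~$U$. They play the role of the enlarged connected components in~\cite[Section~6]{EHR}, and the next proof is the counting argument used there.

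\begin{proposition}[Confinement]\label{prop:clusters}
Assume~\eqref{H}. Then $\Om$ has at most $C$ clusters, each with diameter at most $CR$ and volume at least~$cV$. They can be translated into $B_{CR}$ so that they remain at distance at least $2R$ from each other, and the resulting set is again a minimizer.
\end{proposition}

\begin{proof}
Take a maximal $R$-separated subset of $\supp\Om$. The balls of radius $R/2$ around its points are disjoint. By Proposition~\ref{prop:density}, each contains a part of $\Om$ of volume at least~$cV$. So there are at most $C$ points, and $U$ is covered by $C$ balls of radius~$2R$. Every component of $U$ contains one of these points, which gives the first assertion. Now translate the components of $U$ to disjoint positions in $B_{CR}$. This changes neither the volume nor the spectrum.
\end{proof}

The following bound adapts an argument of Bucur~\cite{Buc}. Using $w_\Om$ in place of the torsion function makes it uniform.

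\begin{proposition}[Perimeter bound]\label{prop:per}
Assume~\eqref{H}. Then $\Per(\Om)\leq CR^{n-1}$.
\end{proposition}

\begin{proof}
Write $w:=w_\Om$. If $v$ is a unit vector in the range of $\Pi_2$, then $|(1+H_\Om)v|\leq C$ by~\eqref{eq:rho}. Hence $|v|\leq Cw$ by the maximum principle. Taking the supremum over $v$ gives $\rho_2\leq Cw^2$.

Let $t>0$ be small. We test the equation of $w$ with $\min\{w,2t\}$, and recall that $\cP(\Om)=\int_\Om(1-w)$. This gives
\[
\int_{\{w<2t\}}|\nabla w|^2\leq2t\,\cP(\Om),\qquad\text{and also}\qquad\int_{\{w<2t\}}w^2\leq8t^2\cP(\Om).
\]
By~\eqref{eq:cut} with $\chi=\min\{1,(w/t-1)_+\}$, the set $\{w>t\}$ is a competitor with cost $Ct\,\cP(\Om)$ and gain $W(\frac12)|\{0<w\leq t\}|$. So $|\{0<w\leq t\}|\leq Ct\,\cP(\Om)$, by Corollary~\ref{cor:almost}. The coarea formula and the Cauchy--Schwarz inequality now yield
\[
\frac1t\int_0^t\Per(\{w>s\})\,ds=\frac1t\int_{\{0<w<t\}}|\nabla w|\leq C\cP(\Om).
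\]
Let $t\to0$, and use the lower semicontinuity of the perimeter and~\eqref{eq:apriori}.
\end{proof}

\section{The energy of the free boundary}\label{sec:boundary}

We now show that any energy per unit area achieved along some limit shape can also be achieved along a polytope. Minimality plays no role in this section.

\begin{proposition}[Transplantation]\label{prop:transplant}
Let $R_j\to\infty$ and $\cP(\Om_j)\leq CR_j^{n-1}$. Assume that $R_j^{-1}\Om_j$ converges in $L^1$ to a set $\Om_\infty$ with $0<\Per(\Om_\infty)<\infty$, and that
\[
R_j^{1-n}\,\overline D(\Om_j)\longrightarrow\theta\Per(\Om_\infty).
\]
Let $K$ be a bounded open convex polytope and $\theta'>\theta$. Then there are $b>0$ and, for all large $R$, sets $G_R$ that coincide with $RK$ outside the $b$-neighborhood of $\partial(RK)$, such that
\[
\cF(G_R)\leq\theta'\Per(K)R^{n-1}.
\]
\end{proposition}

\begin{proof}
Fix a small $\eta>0$.

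\subsubsection*{Step 1: Selection of a cube}
We use De Giorgi's structure theorem~\cite[Chapter~15]{Mag} and Vitali's covering theorem. They provide finitely many disjoint closed cubes $Q^i$ of side $2s_i$, centered on the reduced boundary of $\Om_\infty$ and with one axis normal to it, such that
\[
\sum_i(2s_i)^{n-1}\geq(1-\eta)\Per(\Om_\infty),\qquad|(\Om_\infty\triangle P^i)\cap Q^i|\leq\eta^2s_i^n.
\]
Here $P^i$ is the tangent half-space at the center of~$Q^i$.

In the cube $R_jQ^i$ we use coordinates adapted to it, and set $s:=s_iR_j$ and $h:=R_j^{1/2}$. Let $\mu_j$ be the measure associated with $w_{\Om_j}$. As $\ell$ ranges over $((1-2\eta)s,(1-\eta)s)$, the average of $\mu_j(S_{3h})$ is at most $ChR_j^{n-1}/(\eta s)=o(R_j^{n-1})$. For large $j$, the average of $|(\Om_j\triangle R_jP^i)\cap S_1|$ is at most $4\eta s^{n-1}$. So for large $j$ we can choose $\ell$ in this range with
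\begin{equation}\label{eq:shell}
\mu_j(S_{3h})+|(\Om_j\triangle R_jP^i)\cap S_1|+hs^{n-2}+\frac{s^{n-1}}h\leq5\eta s^{n-1},\qquad\ell+3h<s.
\end{equation}
Let $\chi_-^i$ be the corresponding inner cutoff. By Lemma~\ref{lem:loc}, for large $j$,
\[
\sum_i\overline D(\Om_j;\chi_-^i)\leq\overline D(\Om_j)+o(R_j^{n-1})\leq\frac{\theta+\eta}{1-\eta}\sum_i(2s_iR_j)^{n-1}.
\]
We can therefore fix $j$ and $i$ such that~\eqref{eq:shell} holds and $\chi_-:=\chi_-^i$ satisfies
\begin{equation}\label{eq:cell}
\overline D(\Om_j;\chi_-)\leq\frac{\theta+\eta}{1-\eta}(2s)^{n-1}.
\end{equation}

\subsubsection*{Step 2: Covering the facets}
Now let $R\to\infty$, keeping $j$, $s$, $\ell$ and $h$ fixed. On each facet of $RK$ we place a grid of cubes of side $2s$, centered on the facet. We omit those within a suitable constant distance of its relative boundary. The remaining $N$ cubes have disjoint interiors, and $RK$ meets each of them in a half-cube. They cover $\partial(RK)$ except for a part of area $O(R^{n-2})$, and $N(2s)^{n-1}\leq\Per(K)R^{n-1}$.

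For each of these cubes, take a rigid motion that maps $R_jQ^i$ onto it and $R_j(P^i\cap Q^i)$ onto the half contained in~$RK$. We glue the image of $\Om_j$ inside with $RK$ outside, as in Lemma~\ref{lem:glue}. Let $G_R$ be the set obtained after these $N$ operations.

We estimate $D_E(G_R)$ by the first inequality in Lemma~\ref{lem:loc}(2). The partition consists of the $N$ copies of $\chi_-$, the $N$ copies of $\chi_0$, and the product $\chi$ of the copies of~$\chi_+$. Let $w:=\min\{1,\dist(\cdot,\Rn\setminus RK)\}$. Each copy of $\chi_0$ contributes at most $C\eta s^{n-1}$, by~\eqref{eq:shell} and Lemma~\ref{lem:glue} with $w_2=w$. Applying Lemma~\ref{lem:loc}(3) to $\chi w$, we also get
\[
D_E(G_R;\chi)=D_E(RK;\chi)\leq C\int|\nabla\chi|^2+C|\{0<w<1\}\cap\supp\chi|\leq CN\eta s^{n-1}+O(R^{n-2}).
\]
Hence, uniformly for $E\leq2$,
\begin{equation}\label{eq:tiling}
D_E(G_R)\leq N\big(D_E(\Om_j;\chi_-)+C\eta s^{n-1}\big)+O(R^{n-2}).
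\end{equation}

\subsubsection*{Step 3: Conclusion}
In case~\eqref{F:R}, we integrate~\eqref{eq:tiling} with respect to~$\nu$. In case~\eqref{F:S}, we have $\cP(G_R)=O(R^{n-1})$ by Proposition~\ref{prop:compare}, so $E_{G_R}\to1$ by~\eqref{eq:fermi}. We then use the bound $\cF(G_R)\leq D_{E_{G_R}}(G_R)$ and the upper semicontinuity of $E\mapsto D_E(\Om_j;\chi_-)$. In both cases, \eqref{eq:cell} gives
\[
\limsup_{R\to\infty}R^{1-n}\cF(G_R)\leq\Big(\frac{\theta+\eta}{1-\eta}+C\eta\Big)\Per(K).
\]
This is less than $\theta'\Per(K)$ if $\eta$ is small.
\end{proof}

\section{Proof of Theorems~\ref{th:sum} and~\ref{th:riesz}}\label{sec:proof}

Let $\cF$ be either~\eqref{F:R} or~\eqref{F:S}, and define
\[
\sigma:=\limsup_{V\to\infty}\frac{\cM(V)}{\Per(B^*)V^{1-1/n}}.
\]
By~\eqref{eq:apriori}, $0<\sigma<\infty$. Take any sequence of minimizers $\Om_j$ with volumes $V_j=R_j^n\to\infty$.

\subsubsection*{Step 1: Convergence in measure}
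We first translate the clusters of each $\Om_j$ as in Proposition~\ref{prop:clusters}. The sets $R_j^{-1}\Om_j$ then lie in a fixed ball, and their perimeters are bounded by Proposition~\ref{prop:per}. Along a subsequence, they converge in $L^1$ to a set $\Om_\infty$ of unit volume and finite perimeter. By~\eqref{eq:apriori}, we may also assume that $R_j^{1-n}\overline D(\Om_j)\to\theta\Per(\Om_\infty)$ for some $\theta>0$.

Apply Proposition~\ref{prop:transplant} to a polytope $K$ of unit volume. Since $|G_R|=R^n+O(R^{n-1})$, Proposition~\ref{prop:volume} gives
\[
\cM(R^n)\leq\cF(G_R)+O(R^{n-3/2})\leq\theta'\Per(K)R^{n-1}+O(R^{n-3/2}).
\]
Letting $R\to\infty$, and then $\theta'\to\theta$ and $\Per(K)\to\Per(B^*)$, we find that $\sigma\leq\theta$. Since $\overline D\leq\cF$, it follows that
\[
\theta\Per(\Om_\infty)\leq\liminf_{j\to\infty}R_j^{1-n}\cM(V_j)\leq\sigma\Per(B^*)\leq\theta\Per(B^*).
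\]
By the isoperimetric theorem, $\Om_\infty$ is a ball and equality holds throughout. In particular $\theta=\sigma$.

Recall that different clusters have volume at least $cV_j$ and are at distance at least~$2R_j$. Since the limit is a ball, there is only one cluster for large~$j$. So we have merely translated~$\Om_j$. As the sequence was arbitrary, all rescaled minimizers converge in $L^1$ to $B^*$ up to translations, and
\begin{equation}\label{eq:limit}
\cM(V)=\big(\sigma+o(1)\big)\Per(B^*)V^{1-1/n}\qquad\text{as }V\to\infty.
\end{equation}

\subsubsection*{Step 2: Uniform convergence}
Assume that $R_j^{-1}\Om_j\to B^*$ in~$L^1$, and fix a small $t>0$. If $\supp\Om_j$ has a point outside $(1+t)R_jB^*$, then Proposition~\ref{prop:density} gives $|\Om_j\setminus R_jB^*|\geq ct^nV_j$ for large~$j$. Likewise, if $\supp(\Rn\setminus\Om_j)$ meets $(1-t)R_jB^*$, then $|R_jB^*\setminus\Om_j|\geq ct^nV_j$. Both contradict the convergence in~$L^1$. Thus, for large $j$ and up to null sets,
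\[
(1-t)B^*\subset R_j^{-1}\Om_j\subset(1+t)B^*.
\]

We now undo the dilation. This gives the inclusions in both theorems, while Proposition~\ref{prop:per} gives the perimeter bounds and~\eqref{eq:limit} gives the two expansions.

\subsubsection*{Step 3: The constants}
The functionals~\eqref{F:S} and~\eqref{F:R} with $\gamma=1$ share the same $\overline D=D_1$. So Proposition~\ref{prop:transplant}, applied to the minimizers of either one, produces competitors for the other. Hence they have the same constant~$\sigma_1$. The bound $\sigma_\gamma\leq\frac14L_{\gamma,n-1}$ follows by testing with balls, since $\cF(RB^*)=(\frac14L_{\gamma,n-1}+o(1))\Per(B^*)R^{n-1}$ by~\cite{FG}.

Finally, let $\gamma\geq\frac32$ and $\kappa:=\gamma+\frac{n-1}2$. We use the following consequence of the operator-valued Lieb--Thirring inequality of Laptev and Weidl~\cite{LW}, for which see~\cite{Wei,GLW}. If $O\subset\R^{n-1}\times\R$ is open and has finite measure, then
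\[
\sum_j(1-\lambda_j(O))_+^\gamma\leq L_{\gamma,n-1}\int_{\R^{n-1}}\sum_I\sum_{l\geq1}\Big(1-\frac{\pi^2l^2}{|I|^2}\Big)_+^\kappa\,dx',
\]
where $I$ runs over the components of the section $\{x_n:(x',x_n)\in O\}$. By monotonicity, the innermost sum is at most $L_{\kappa,1}|I|$. By the trapezoidal rule, it equals $L_{\kappa,1}|I|-\frac12+o(1)$ as $|I|\to\infty$. Note also that $L_{\gamma,n-1}L_{\kappa,1}=L_{\gamma,n}$.

Apply Proposition~\ref{prop:transplant} with $\theta=\sigma_\gamma$ and $K=(0,1)^{n-1}\times(0,t)$. Choose an open set $O\supset G_R$ with $|O\setminus G_R|\leq1$. For $x'$ in a set of measure $(R-2b)^{n-1}$, the section of $O$ contains an interval of length $tR-2b$. Therefore, as $R\to\infty$,
\[
\big(\tfrac12L_{\gamma,n-1}-o(1)\big)R^{n-1}\leq\cF(O)\leq\cF(G_R)+L_{\gamma,n}\leq\theta'\big(2+2(n-1)t\big)R^{n-1}+L_{\gamma,n}.
\]
Letting $t\to0$ and $\theta'\to\sigma_\gamma$, we obtain $\sigma_\gamma\geq\frac14L_{\gamma,n-1}$. This completes the proof.\qed

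\appendix

\section{A deferred proof}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
The heat kernel bound implies that
\begin{equation}\label{eq:specmeasure}
\sum_j(1+\sqrt{\lambda_j})^{-n-1}u_j(x)^2\leq C,
\end{equation}
and the analogous bound holds in~$\Rn$. This gives $\|p(H_\Om)(x,\cdot)\|\leq C_p$. The other two estimates are then trivial for $r\leq1$, so we assume that $r\geq1$.

Let $\phi$ be an even function with $|\phi(\tau)|\leq C(1+|\tau|)^{-n-1}$ and $\supp\widehat\phi\subset[-\frac r2,\frac r2]$. By finite propagation speed for the wave equation,
\begin{equation}\label{eq:speed}
\phi(\sqrt{H_\Om})(x,\cdot)=\phi(\sqrt{H_\Rn})(x,\cdot).
\end{equation}
Fix a real even Schwartz function $\omega$ on $\R$ such that $\widehat\omega(t):=\int e^{-it\tau}\omega(\tau)\,d\tau$ is supported in $[-\frac14,\frac14]$ and equals $1$ near~$0$. Let $\omega_r(\tau):=r\omega(r\tau)$. Convolution with $\omega_r$ preserves polynomials.

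If $F(\tau):=p(\tau^2)$, then $|F*\omega_r-F|\leq C_pr^{-2}(1+|\tau|)^{-n-1}$. The last estimate of the lemma follows from~\eqref{eq:speed} with $\phi=F*\omega_r$ and from~\eqref{eq:specmeasure}.

Now let $F(\tau):=(E-\tau^2)_+$. This function is Lipschitz, uniformly for $E\leq2$, and is a polynomial on each of the three intervals determined by $\pm\sqrt E$. Hence
\[
|F*\omega_r-F|(\tau)\leq\frac Cr\sum_\pm\big(1+r|\tau\mp\sqrt E|\big)^{-n-1}.
\]
The function $\psi:=\omega^2*(1+|\cdot|)^{-n-1}$ is comparable to $(1+|\tau|)^{-n-1}$, and $\supp\widehat\psi\subset[-\frac12,\frac12]$. So, for a large constant $C'$,
\[
\phi(\tau):=F*\omega_r(\tau)-\frac{C'}r\sum_\pm\psi\big(r(\tau\mp\sqrt E)\big)
\]
satisfies $\phi\leq F$ and $\int_\Rn(F-\phi)(|\xi|)\,d\xi\leq Cr^{-2}$. By~\eqref{eq:speed},
\[
(E-H_\Om)_+(x,x)\geq\phi(\sqrt{H_\Om})(x,x)=(2\pi)^{-n}\int_\Rn\phi(|\xi|)\,d\xi\geq W(E)-Cr^{-2}.\qedhere
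\]
\end{proof}

\end{document}
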